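\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\kgl}{\mathrm{kgl}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\fsyn}{\mathrm{fsyn}}
\newcommand{\flf}{\mathrm{flf}}
\newcommand{\nis}{\mathrm{nis}}
\newcommand{\Ex}{\mathrm{Ex}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
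\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definition}
\newtheorem{exs}[thm]{Examples}

\begin{document}

\title{K-motives and modules over effective K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Motivic homotopy theory, algebraic $K$-theory, transfers}
\subjclass[2020]{14F42, 19E08, 19E15}

\begin{abstract}
The stable category of $K$-motives over a noetherian base is shown to
be the category of modules over a motivic ring spectrum. This spectrum
is identified with the effective cover $\kgl$ of algebraic $K$-theory
over every field, over schemes smooth over $\Z$ and over
$\mathbb Q$-schemes. No prime is inverted and resolution of
singularities is not used. As an application, bivariant $K$-theory of
smooth varieties over a perfect field is computed in terms of $\kgl$.
It is also shown that Voevodsky's category of motives over any field is
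the category of modules over the integral motivic cohomology spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The category of $K$-motives of Garkusha and Panin~\cite{GP} is defined
over any field $F$. Their main results say that the $K$-motive of the
point represents algebraic $K$-theory, and that Grayson's
tower~\cite{Gr} is a tower of $K$-motives. This leaves open what the
$K$-motive of a general smooth variety is as a motivic spectrum. In
this paper we answer that question with integral coefficients, over
fields and over more general bases.

Let $DK(S)$ be the category obtained from the $K$-motives over a scheme
$S$ by inverting the Tate object. For every $S$ we prove that $DK(S)$
is the category of modules over a ring spectrum $E_S\in SH(S)$
(Theorem~\ref{modules}). We then identify $E_S$ with the effective
cover $\kgl_S$ of algebraic $K$-theory. The result is a symmetric
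monoidal equivalence
   $$\Mod_{\kgl}(SH(S))\simeq DK(S),\qquad \kgl\wedge X_+\mapsto M_K(X)$$
(Theorem~\ref{main}). It holds over all fields, regular schemes
containing a field, schemes smooth over $\Z$, and arbitrarily singular
$\mathbb Q$-schemes. Over any other base it holds after inverting the
characteristics of the imperfect residue fields.

Under this equivalence the Grayson tower of $X$ becomes the slice tower
of $\kgl$ smashed with $X_+$. Over a perfect field the bivariant
$K$-groups of~\cite{GP} become
   $$K_i(U,X)\cong SH(F)(U_+[i],\kgl\wedge X_+)$$
for all smooth $U$ and $X$ (Corollaries~\ref{tower} and~\ref{bivariant}).
The module theorem also applies to finite correspondences. It gives
   $$\Mod_{H\Z}(SH(F))\simeq DM(F,\Z)$$
over every field $F$ (Theorem~\ref{voev}).

The last equivalence is due to R\"ondigs--{\O}stv{\ae}r~\cite{RO} in
characteristic zero. In characteristic $p$ it was proved after
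inverting $p$ by Hoyois--Kelly--{\O}stv{\ae}r~\cite{HKO}. It was
extended to regular bases by Cisinski--D\'eglise~\cite{CD2} and to
noetherian bases by Zhang~\cite{Zh}, again with the residue
characteristics inverted. For $K$-theory, the bispectrum of the point
over a perfect field was identified with $\kgl$ in~\cite{GP1}.
Bachmann~\cite{B1} and Garkusha~\cite{Ga} described $\kgl$-modules over
a field by finite flat and by matrix transfers, after inverting $p$.
Over a field, these module theorems rest on the dualizability of smooth
varieties, which needs resolution of singularities or alterations.
Integral theorems were known for framed and finite syntomic
transfers~\cite{Ho2,EHKSY2}, where the correspondences have smooth
moduli. The moduli of $K$-correspondences are singular.

Our main idea is to factor a smooth scheme, locally, as an \'etale map
to $\mathbb P^n$ followed by the projection, and to show that
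forgetting transfers commutes with the direct image along each factor.
For the \'etale map this is an identity between presheaves on a Zariski
compactification, whose singularities do no harm. For the projection it
is duality. The two steps are close to the support property and the
weak purity of Cisinski--D\'eglise~\cite[\S\S6.3, 11.4]{CD}. To
identify $E_S$ we restrict it to a point of $S$, as in~\cite{Ho2,B2}.
We prove that the restriction is effective by a translation argument,
and we compute its infinite loop space by carrying out Voevodsky's
cancellation~\cite{Vo} on henselian neighbourhoods of the fibre.

We do not prove the integral identification of $E_S$ over every base.
The remaining case is described in Section~\ref{remarks}.

By a \emph{base} we mean a separated noetherian scheme of finite Krull
dimension. We write $Sm/S$ for the category of smooth separated
$S$-schemes of finite type, and we use the language of
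$\infty$-categories.

\section{Motivic spectra}

This section recalls what we need about $SH(S)$. The references for the
six operations are~\cite{Ay,CD}.

Let $Pre(S)$ be the category of presheaves of spectra on $Sm/S$ that
take finite disjoint unions to products. Its motivic localization is
$L:Pre(S)\to SH_{S^1}(S)$. Let $\G$ be the summand of $\G_m$
complementary to the unit section, and put
$T=\G[1]\simeq\A^1/(\A^1-0)$. Inverting $\G$ gives $SH(S)$, with
adjoint functors $\Sigma^\infty$ and $\Omega^\infty$ between
$SH_{S^1}(S)$ and $SH(S)$.

A \emph{prespectrum} is a sequence of presheaves $F_n$ with bonding
maps $F_n\to\Omega_\G F_{n+1}$. It represents the spectrum
$F=\colim_n\Sigma_\G^{-n}\Sigma^\infty F_n$, and
\begin{equation}\label{loops}
   \Omega^\infty\Sigma^n_\G F\simeq\colim_m\Omega_\G^mLF_{n+m}.
\end{equation}
Inverse images $f^*$, and their left adjoints $f_\sharp$ for smooth
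$f$, are computed levelwise on prespectra.

A spectrum is \emph{$n$-effective} if it lies in the localizing
subcategory generated by the $\Sigma^n_TX_+$, $X\in Sm/S$. The functor
$\Omega^\infty$ is conservative on effective ($=0$-effective) spectra.
We write $f_n$ for the $n$-effective cover and $\kgl=f_0\KGL$.

\begin{thm}\label{six}
$(1)$ {\rm\cite[Proposition B.3]{BH}} The functors
$s^*:SH(S)\to SH(k(s))$, $s\in S$, are jointly conservative.

$(2)$ {\rm\cite{EK}} For a field of characteristic $p$, pullback to the
perfect closure is an equivalence on $SH(-)[1/p]$.

$(3)$ {\rm\cite{Ay,Ho1}} Let $q:Y\to S$ be smooth and proper with
tangent bundle $\tau$, and put $R=q_\sharp\Sigma^{-\tau}$. Let
$\epsilon:q^*R\to\id$ be obtained by collapsing the complement of the
diagonal and applying homotopy purity. Then $\epsilon$ is the counit of
an adjunction $q^*\dashv R$. The unit at $N$ is $\eta\wedge N$ for a
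morphism $\eta:\mathbf 1\to R(\mathbf 1)$.
\end{thm}

Let $Cor^\fr(S)$ and $Cor^\fsyn(S)$ be the categories of framed and of
finite syntomic correspondences~\cite{EHKSY1}. A \emph{framed presheaf}
is a presheaf of spectra on $Cor^\fr(S)$ taking finite sums to
products.

\begin{thm}\label{framed}
$(1)$ {\rm\cite[Lemma 16, Theorem 18]{Ho2}} Framed motivic spectra form
a symmetric monoidal category equivalent to $SH(S)$. Hence a framed
presheaf $F$ has a framed suspension spectrum
$\Sigma^\infty_\fr F\in SH(S)$, which is effective. Forgetting framed
transfers commutes with inverse images, both $S^1$-stably and stably.

$(2)$ {\rm\cite[\S\S3.4--3.5]{EHKSY1}, \cite{GP2,AGP}} Let $F$ be a
connective framed presheaf over a perfect field. Then the maps
$L\Omega_\G F\to\Omega_\G LF$ and
$LF\to\Omega^\infty\Sigma^\infty_\fr F$ are equivalences.

$(3)$ {\rm\cite[\S5]{HJNTY}, \cite{B2}, \cite{BEM}} Let $\mathrm{Vect}$
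be the stack of vector bundles, with transfers given by direct images.
The map $\mathrm{Vect}\to KH$ induces an equivalence of commutative
algebras $\Sigma^\infty_\fr\mathrm{Vect}^{gp}\simeq\kgl_S$. This
spectrum is stable under base change.
\end{thm}

The first equivalence in (2) is part of the proof of framed
cancellation. It comes from two properties of a homotopy invariant
framed presheaf of abelian groups $P$. The sheaf $P_\nis$ is strictly
homotopy invariant, and $R\Gamma_\nis(V,P_\nis)=P(V)$ for every open
subscheme $V$ of the affine line over a function field.

Now let $g:X\to Y$ be an \'etale morphism of finite type between bases.
By Zariski's main theorem $g=pj$, where $j:X\to\bar X$ is an open
immersion and $p:\bar X\to Y$ is finite. For $W\in Sm/X$ the graph
embeds $W$ in $W\times_Y\bar X$ as an open and closed subscheme.
Therefore $j^*F$ is a direct summand of $g^*p_*F$ for every
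$F\in Pre(\bar X)$. We denote by
   $$\theta_F:g_\sharp j^*F\to p_*F$$
the adjoint of the inclusion of this summand.

\begin{lem}\label{theta}
Let $F=(F_n)$ be a prespectrum over $\bar X$. Suppose that the
Nisnevich stalks of every $F_n$ vanish at all points lying over
$\bar X-X$. Then $(\theta_{F_n})$ is an equivalence in $SH(Y)$.
\end{lem}

\begin{proof}
A finite scheme over a henselian local scheme is a finite disjoint
union of henselian local schemes. So $p_*$ preserves Nisnevich local
equivalences. It also commutes with $\A^1$-localization, with
$\Omega_\G$ and with colimits of presheaves. By~\eqref{loops} the
functor $p_*:SH(\bar X)\to SH(Y)$ is computed levelwise.

The hypothesis says that $j_\sharp j^*F_n\to F_n$ is a Nisnevich local
equivalence. So our map is $\theta:g_\sharp F'\to p_*j_\sharp F'$ for
the object $F'=j^*F$ of $SH(X)$. This is the purity isomorphism
$g_\sharp\simeq g_!$.

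To check it directly, note that $\theta$ commutes with base change, by
smooth and proper base change. By Theorem~\ref{six}(1) we may assume
that $Y$ is the spectrum of a field. Then $g$ is finite \'etale, $j$ is
open and closed, and $\theta$ is the equivalence $g_\sharp\to g_*$ of
Theorem~\ref{six}(3).
\end{proof}

\section{Transfers and modules over them}

\begin{defs}
For $U,X\in Sm/S$ let $c_S(U,X)$ be one of the following.
\begin{itemize}
\item[(a)] The groupoid of isomorphisms of $\cP_S(U,X)$. This is the
category of coherent $\cO_{U\times_SX}$-modules that are flat over $U$
and have support finite over $U$.
\item[(b)] The groupoid of spans $U\leftarrow Z\to X$ over $S$ with $Z$
finite and flat over $U$.
\item[(c)] For regular $S$, the group of Voevodsky's finite
correspondences from $U$ to $X$.
\end{itemize}
In each case an element has a \emph{support}, which is a closed subset
of $U\times_SX$ finite over $U$.
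\end{defs}

These are the morphisms of a semiadditive symmetric monoidal
$(2,1)$-category $Cor(S)$, which receives $Sm/S$ by taking graphs. In
case (a) composition is convolution of kernels, as in~\cite[\S3]{GP}.
All coherences come from regarding a kernel as an $S$-linear functor
between derived categories~\cite{BFN}.

Consider the presheaves of spectra on $Cor(S)$ that take finite sums to
products, with the Day convolution. The presheaf $h(X)=h_S(X)$
represented by $X$ is the group completion of $c_S(-,X)$. We write
$h(X\wedge\G^n)$ for the evident summand of $h(X\times\G_m^n)$.

\begin{defs}
The category $D^\eff(S)$ is the localization of this category of
presheaves at the Nisnevich squares and the maps
$h(X\times\A^1)\to h(X)$. The category $D(S)$ is obtained from it by
inverting $\G$. In cases (a), (b), (c) we denote $D(S)$ by $DK(S)$,
$SH^\flf(S)$, $DM(S)$ respectively. The \emph{$K$-motive} $M_K(X)$ is
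the image of $h(X)$ in $DK^\eff(S)$ or in $DK(S)$.
\end{defs}

In case (a) the spectrum $h(X)(U)$ is the direct sum $K$-theory of
$\cP_S(U,X)$. So over a field our presheaves are the modules over the
spectral category $\cO_{K^\oplus}$ of~\cite{GP}. The homotopy category
of $DK^\eff(F)$ is therefore their category
$SH^{\mathrm{mot}}\cO_{K^\oplus}\simeq SH^{\mathrm{mot}}\cO_K$.

There is an adjunction
   $$\gamma:SH(S)\rightleftarrows D(S):u,$$
where $\gamma$ is symmetric monoidal and $u$ forgets transfers. For
$f:Y\to S$ in $Sm/S$, base change $Cor(S)\to Cor(Y)$ has a left
adjoint, which regards a $Y$-scheme as an $S$-scheme. This gives
$f_\sharp:D(Y)\rightleftarrows D(S):f^*$. Both functors commute with
$\gamma$. Smooth base change and the projection formula hold, because
they hold on representable presheaves.

The next lemma is proved as in~\cite[\S5]{GP}.

\begin{lem}\label{forget}
Forgetting transfers commutes with motivic localization. The functor
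$u:D(S)\to SH(S)$ is conservative and preserves colimits. The spectrum
$u\gamma(X_+)$ is represented by the prespectrum
$(h(X\wedge\G^n))_{n\geq0}$.
\end{lem}

\begin{proof}
On presheaves, forgetting transfers is conservative and preserves
colimits. For the first claim it suffices to show that the generating
equivalences become motivic equivalences.

Let $W$ be henselian local with closed point $w$. A support in
$W\times_SX$ is a disjoint union of local schemes. Hence $h(X)(W)$ is a
direct sum indexed by the closed points $v$ of the fibre $X_w$. The
summand of $v$ depends only on the henselization of $W\times_SX$ at
$v$. It follows that $h(-)(W)$ takes Nisnevich squares to cocartesian
squares.

Next, external product with $\id_{\A^1}$, followed by the
multiplication of $\A^1$, shows that $h(X\times\A^1)\to h(X)$ is an
$\A^1$-homotopy equivalence. This proves the first claim.

Forgetting transfers also commutes with $\Omega_\G$ and with filtered
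colimits. So $u$ is computed levelwise on prespectra by~\eqref{loops},
and the other claims follow.
\end{proof}

\section{Motives as modules}

Here $D$ is any of the three theories. For a smooth morphism $f$, the
equivalence $\gamma f_\sharp\simeq f_\sharp\gamma$ has mates
$f^*u\simeq uf^*$ and
   $$\Ex_f:f_\sharp u\to uf_\sharp.$$
The maps $\Ex_f$ are compatible with composition in $f$.

\begin{prop}\label{etale}
Let $g:X\to Y$ be an \'etale morphism in $Sm/S$. Then $\Ex_g$ is an
equivalence on the unit of $D(X)$.
\end{prop}

\begin{proof}
Factor $g=pj$ as above, and let $V$ be the torus $\G_m^n$ over $X$. For
$W\in Sm/\bar X$ let
   $$\bar c(W)\subset c_X(W\times_{\bar X}X,V)$$
consist of the correspondences whose support is finite over $W$. This
condition is stable under sums and under pullback in $W$. So the group
completion of $\bar c$ is an object of $Pre(\bar X)$. Let $F_n$ be its
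summand corresponding to $\G^n$. External product with $\id_{\G_m}$
makes $F=(F_n)$ a prespectrum, and $j^*F_n=h_X(X\wedge\G^n)$.

Let $W$ be henselian local, with closed point over $\bar X-X$. A
nonempty support finite over $W$ meets the closed fibre, whereas all
supports lie over $X$. Hence $F_n(W)=0$, and Lemma~\ref{theta} applies
to $F$.

Now let $W\in Sm/Y$. Put $W_X=W\times_YX$ and
$\bar W=W\times_Y\bar X$, so that $W\times_YV=W_X\times_XV$. We claim
that
\begin{equation}\label{key}
   c_Y(W,V)=\bar c(\bar W),
\end{equation}
naturally in $W$. Indeed, $\bar W\to W$ is finite, so a closed subset
of $W\times_YV$ is finite over $W$ if and only if it is finite over
$\bar W$. In that case it is also finite over $W_X$. The map $W_X\to W$
is \'etale, so flatness over $W$ is the same as flatness over $W_X$.
This proves the claim in cases (a) and (b). In case (c), for the same
reason, dominance over a component and the multiplicities of pullbacks
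are the same over $W$ and over $W_X$.

Thus the prespectrum $(h_Y(X\wedge\G^n))$ equals $p_*F$. It represents
$ug_\sharp\mathbf 1$ by Lemma~\ref{forget}. The map $\Ex_g$ is adjoint
to the inclusions $c_X(W,V)\to c_Y(W,V)$ for $W\in Sm/X$.
Under~\eqref{key} such an inclusion is that of the summand given by the
graph $W\subset\bar W$. So $\Ex_g=\theta_F$, which is an equivalence.
\end{proof}

\begin{prop}\label{proper}
Let $q:Y\to S$ be smooth and proper. Then $\Ex_q$ is an equivalence on
every object of $D(Y)$.
\end{prop}

\begin{proof}
We first transport the adjunction of Theorem~\ref{six}(3) to $D$. Let
$a,b:W\to Y$ be smooth morphisms in $Sm/S$ and let $Z\subset W$ be
closed. Define an endofunctor of $D(Y)$ by
   $$\Phi_{W,Z}(M)=a_\sharp\bigl(\gamma(W/(W-Z))\otimes b^*M\bigr).$$
It preserves colimits. It is covariant for maps $W\to W'$ that commute
with $a,b$ and send $W-Z$ into $W'-Z'$.

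Let $N\to Y\times_SY\times\A^1$ be the deformation to the normal bundle
of the diagonal. Both projections $N\to Y$ are smooth. On the fibre
$\tau$ over $0$ they agree with the bundle projection. Base change, the
collapse map and the fibres over $1$ and $0$ give
\begin{equation}\label{zigzag}
   q^*q_\sharp\simeq\Phi_{Y\times Y,Y\times Y}\to
   \Phi_{Y\times Y,Y}\to\Phi_{N,Y\times\A^1}\leftarrow
   \Phi_{\tau,Y}\simeq\Sigma^\tau.
\end{equation}

Evaluate the two arrows into $\Phi_{N,Y\times\A^1}$ on $\gamma(V_+)$,
$V\in Sm/Y$. The scheme $N\times_{b,Y}V$ is the deformation space of
the smooth pair $V\subset Y\times_SV$ over $Y$. So these arrows are the
images under $\gamma$ of the homotopy purity equivalences~\cite{MV}.
The Tate twists of the $\gamma(V_+)$ generate $D(Y)$, hence the two
arrows are equivalences of functors.

Put $R=q_\sharp\Sigma^{-\tau}:D(Y)\to D(S)$. Then~\eqref{zigzag}
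defines $\epsilon_D:q^*R\to\id$ with
$\epsilon_D\gamma\simeq\gamma\epsilon$. The projection formula defines
$\eta_D=\gamma(\eta)\otimes-:\id\to Rq^*$. The two composites
   $$q^*\to q^*Rq^*\to q^*,\qquad R\to Rq^*R\to R$$
are equivalences on the image of $\gamma$, by Theorem~\ref{six}(3). All
these functors preserve colimits, so the composites are equivalences.
It follows that $\epsilon_D$ is the counit of an adjunction
$q^*\dashv R$.

For $P\in SH(S)$ and $M\in D(Y)$ we now have
\begin{multline*}
   \Map(P,RuM)\simeq\Map(q^*P,uM)\simeq\Map(q^*\gamma P,M)\\
   \simeq\Map(\gamma P,RM)\simeq\Map(P,uRM).
\end{multline*}
Since $\epsilon_D\gamma\simeq\gamma\epsilon$, this composite is induced
by the mate $Ru\to uR$ of $\gamma R\simeq R\gamma$. So that mate is an
equivalence. Finally, $u$ commutes with $\Sigma^{\pm\tau}$, because
Thom spectra are invertible. Hence $\Ex_q$ is an equivalence.
\end{proof}

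We can now prove the module theorem.

\begin{thm}\label{modules}
Let $S$ be a base, regular in case $(c)$. Then $\gamma$ induces a
symmetric monoidal equivalence
   $$\Mod_{u(\mathbf 1)}(SH(S))\simeq D(S).$$
In particular, $X_+\wedge u(\mathbf 1)\simeq u\gamma(X_+)$ for every
$X\in Sm/S$.
\end{thm}

\begin{proof}
Consider the natural map $a_P:P\wedge u(\mathbf 1)\to u\gamma(P)$ for
$P\in SH(S)$. If $P=X_+$ and $f:X\to S$ is the structure morphism, then
$a_P$ is $\Ex_f$ evaluated on the unit.

Suppose that $X$ has an \'etale $S$-morphism $g$ to $\mathbb P^n_S$,
and let $q:\mathbb P^n_S\to S$ be the projection. Then $\Ex_f$ is the
composite
   $$q_\sharp g_\sharp u(\mathbf 1)\to q_\sharp ug_\sharp(\mathbf 1)
     \to uq_\sharp g_\sharp(\mathbf 1).$$
It is an equivalence by Propositions~\ref{etale} and~\ref{proper}.

Every smooth $S$-scheme is Zariski locally of this form, so the Tate
twists of such $X_+$ generate $SH(S)$. Both sides of $a_P$ commute with
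colimits and Tate twists. Hence $a_P$ is an equivalence for all $P$.

The adjunction $\gamma\dashv u$ lifts to an adjunction between
$u(\mathbf 1)$-modules and $D(S)$, with symmetric monoidal left
adjoint. Its unit on a free module is $a_P$. Free modules generate and
$u$ preserves colimits, so the unit is an equivalence. Since $u$ is
conservative, so is the counit.
\end{proof}

\section{The Grayson spectrum}

From now on $h$ refers to case (a). Let $S=\Spec A$, let $X\in Sm/S$ be
affine, and let $R$ be any $A$-algebra. We write $\cP(R,X)$ for the
category of $R\otimes_A\cO(X)$-modules that are finitely generated
projective over $R$. Its direct sum $K$-theory is $h(X)(R)$. This
agrees with the earlier notation for smooth $R$, and it commutes with
filtered colimits in $R$.

\begin{defs}
The \emph{Grayson spectrum} of a base $S$ is the commutative algebra
$E_S=u(\mathbf 1)\in SH(S)$. It is represented by the prespectrum
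$(h(\G^n))$, where $h(\G^0)=h(S)=\mathrm{Vect}^{gp}$.
\end{defs}

Send a span $U\leftarrow Z\to X$ to the direct image of $\cO_Z$. This
defines symmetric monoidal functors
$Cor^\fr(S)\to Cor^\fsyn(S)\to Cor(S)$. They make $h(S)$ the framed
algebra of Theorem~\ref{framed}(3). By adjunction we get a morphism of
commutative algebras
   $$\kappa_S:\kgl_S=\Sigma^\infty_\fr h(S)\to E_S.$$
The composite $\Sigma^\infty h(S)\to\kgl_S\to E_S$ is the canonical map
from level $0$. The maps $\kappa_S$ are compatible with the base change
maps $f^*E_S\to E_{S'}$ for $f:S'\to S$.

\begin{lem}\label{regular}
If $f:S'\to S$ is a regular morphism of bases, then
$f^*E_S\to E_{S'}$ is an equivalence.
\end{lem}

\begin{proof}
We may assume that $S$ and $S'$ are affine. By Popescu's
theorem~\cite{Po}, every smooth $S'$-algebra $R$ is a filtered colimit
of smooth $S$-algebras. The value at $R$ of the presheaf inverse image
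of $h_S(\G^n)$ is the corresponding colimit. This is $h_{S'}(\G^n)(R)$.
\end{proof}

The next proposition plays the role of the rational contractibility
used by Suslin~\cite{Su} over a field.

\begin{prop}\label{effective}
Let $K$ be a perfect field and $x:\Spec K\to S$ a morphism. Then
$x^*E_S$ is effective.
\end{prop}

\begin{proof}
Fix $n$. By Lemma~\ref{forget}, $h(\G^n)[n]$ is motivically equivalent
to the cofibre $Q$ of $h(\A^n-0)\to h(\A^n)$. It is enough to prove
that $x^*\Sigma^\infty Q$ is $n$-effective.

Let $\mathcal C$ be the category of pairs $(U,Z)$, where $U\in Sm/S$
and $Z\subset\A^n_U$ is a closed subset finite over $U$. A morphism
$(U',Z')\to(U,Z)$ is a map $f:U'\to U$ with $f^{-1}(Z)\subset Z'$.
Let $\Lambda$ be the colimit-preserving functor from presheaves of
spectra on $\mathcal C$ to presheaves of spectra on $Sm/S$ with
   $$\Lambda(U,Z)=\A^n_U/(\A^n_U-Z).$$

For every presheaf $H$ on $\mathcal C$ we have, naturally in $W$,
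\begin{equation}\label{coend}
   \Lambda(H)(W)\simeq\bigoplus_{a\in\A^n(W)}\cofib\Bigl(
   \colim_{Z\cap a=\emptyset}H(W,Z)\to\colim_ZH(W,Z)\Bigr).
\end{equation}
The colimits are filtered by inclusion of the closed subsets
$Z\subset\A^n_W$ finite over $W$. In the first one, $Z$ has to miss the
graph of $a$.

To prove~\eqref{coend}, note that its right side preserves colimits in
$H$. For the presheaf of sets represented by $(U,Z_0)$, the second
colimit is $\Hom(W,U)$. The first is the set of those $f:W\to U$ for
which $(f,a)$ lands in $\A^n_U-Z_0$. So the two sides agree on
representables.

Now let $H(U,Z)$ be the direct sum $K$-theory of the objects of
$\cP_S(U,\A^n)$ supported in $Z$. The second colimit in~\eqref{coend}
is $h(\A^n)(W)$. Translation by $-a$ is an automorphism of this
spectrum, natural in $(W,a)$. It carries the first colimit to
$h(\A^n-0)(W)$. Therefore
   $$\Lambda(H)\simeq\A^n_+\wedge Q,$$
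which is motivically equivalent to $Q$.

So $x^*\Sigma^\infty Q$ is a colimit of shifts of the spectra
$\A^n_{U_K}/(\A^n_{U_K}-Z_K)$. The subset $Z_K$ is finite over $U_K$,
hence has codimension at least $n$. As $K$ is perfect, $Z_K$ has a
finite stratification by smooth subschemes. By homotopy purity each of
these spectra is a finite extension of Thom spectra of vector bundles
of rank at least $n$. Such Thom spectra are $n$-effective.
\end{proof}

\section{Cancellation}

In this section $S=\Spec A$ is affine, $K$ is a perfect field, and
$x:\Spec K\to S$ is a morphism. Let $F$ be a presheaf of spectra on
smooth affine $S$-schemes. We denote by $F^\natural$ its left Kan
extension from smooth $A$-algebras to all $A$-algebras. The restriction
of $F^\natural$ to smooth $K$-algebras represents $x^*F$.

For $F=h(X)$ with $X$ affine, $F^\natural$ agrees with $h(X)$ on
ind-smooth $A$-algebras. It differs from $h(X)$ on $K$-algebras in
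general, since $K$-correspondences need not lift. In particular it has
no evident $K$-transfers over $K$. It does have framed transfers.

\begin{lem}\label{transfers}
On smooth $K$-algebras, $h(X)^\natural$ is the restriction of a
connective framed presheaf over $K$.
\end{lem}

\begin{proof}
Let $F$ be a presheaf of spectra with finite syntomic transfers on
smooth affine $S$-schemes, taking finite sums to products. Let $F'$ be
its left Kan extension along base change to $Cor^\fsyn(K)$. It is
connective if $F$ is. We show that $F^\natural(B)\to F'(B)$ is an
equivalence for every smooth $K$-algebra $B$.

Both sides preserve colimits in $F$. So we may take $F$ to be
represented by a smooth affine $S$-scheme $V$. Then $F$ and $F'$ are
group completions of the stack of finite syntomic schemes equipped with
a map to $V$. This is a smooth algebraic stack over $A$ with affine
diagonal. Any such stack is left Kan extended from smooth
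$A$-algebras~\cite[Proposition A.0.4]{EHKSY2}. The colimit defining
$F^\natural(B)$ is sifted, so it commutes with group completion.
\end{proof}

Fix a smooth $K$-algebra $B$, an ind-smooth $A$-algebra $C$ with a
surjection $C\to B$, and an integer $i$. For a smooth affine
$\Z$-scheme $Y$, let $C^Y_m$ be the henselization of
$C\otimes\cO(Y\times\Delta^m)$ along the kernel of the map to
$B\otimes\cO(Y\times\Delta^m)$. For affine $X\in Sm/S$ put
   $$H(Y,X)=\pi_i\,|m\mapsto h(X)(C^Y_m)|.$$
By Lemma~\ref{tube},
\begin{equation}\label{H}
   H(Y,X)\cong\pi_i\,|m\mapsto h(X)^\natural(B\otimes\cO(Y\times\Delta^m))|.
\end{equation}
In particular $H(Y,X)\cong H(Y\times\A^1,X)$.

The group $H(Y,X)$ is covariant for $K$-correspondences in $X$. It is
also contravariant for $K$-correspondences in $Y$. Indeed, let
$\beta\in\cP_\Z(Y',Y)$. The algebra $C\otimes\cO(Y\times\Delta^m)$ acts
on the projective module $\beta\otimes_{\cO(Y')}C^{Y'}_m$ through a
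finite $C^{Y'}_m$-algebra. That algebra is henselian along the ideal
defining the fibre. So the action extends uniquely to $C^Y_m$, and we
may tensor with the resulting bimodule.

Both actions are additive in the correspondence. By~\eqref{H} they
depend only on its $\A^1$-homotopy class. External product with a
correspondence between tori is defined in the same way.

Let $e:\G_m\to\G_m$ be the constant map to $1$, and put $\pi=\id-e$.
This is the projector onto $\G$, and it defines the summands
$H(Y\wedge\G,X\wedge\G)$.

\begin{lem}\label{swap}
The transposition acts by $-1$ on $\G\wedge\G$, in either argument
of $H$.
\end{lem}

\begin{proof}
We compute in $K_0^\oplus\cP_\Z(\G_m^2,-)$ modulo $\A^1$-homotopy. Let
$a,b$ be the coordinates on the source. The matrix
$\mathrm{diag}(b,b^{-1})$ is a product of elementary matrices. So
$\mathrm{diag}(a,b)$ is homotopic to $\mathrm{diag}(ab,1)$, and
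$[a]+[b]=[ab]+[1]$.

Composing this relation with the diagonal of $\G_m$ gives
   $$[a,a]+[b,b]=[ab,ab]+[1,1].$$
Applying it in each coordinate separately gives
   $$[ab,ab]\equiv[a,a]+[a,b]+[b,a]+[b,b]$$
modulo maps with a coordinate equal to $1$. The projector
$\pi\boxtimes\pi$ kills such maps. Hence it kills $[a,b]+[b,a]$, which
is the sum of the identity and the transposition.
\end{proof}

The operators in the next proof are those of Voevodsky~\cite{Vo}, in
the form used for modules in~\cite{Su,GP1}. The point is that they are
still defined after henselization.

\begin{prop}\label{cancel}
The map $\sigma:H(pt,X)\to H(\G,X\wedge\G)$,
$\sigma(\delta)=\delta\boxtimes\pi$, is bijective.
\end{prop}

\begin{proof}
Let $Y$ be a torus, let $X'\in Sm/S$ be affine, and put $R=C^Y_m$. Then
$C^{Y\times\G_m}_m$ is the ring $R\langle s\rangle$ of
Lemma~\ref{coker}, where $s$ is the coordinate on $\G_m$. An object of
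$\cP(R\langle s\rangle,X'\times\G_m)$ is an object $M$ of
$\cP(R\langle s\rangle,X')$ together with an automorphism $\vartheta$.

For $N\geq2$ consider the objects for which $s^{N'}-\vartheta$ is
admissible for all $N'\geq N$. By Lemma~\ref{coker} they form a
simplicial subcategory closed under direct sums, and these
subcategories exhaust the whole category. Let $H_N$ be the group
defined like $H(Y\times\G_m,X'\times\G_m)$ from the $N$th subcategory.
Then
   $$H(Y\times\G_m,X'\times\G_m)=\colim_NH_N.$$

By the same lemma, $\coker(s^N-1)$ and $\coker(s^N-\vartheta)$ are
additive functors from the $N$th subcategory to $\cP(R,X')$, compatible
with the simplicial structure. Their difference defines
   $$\rho_N=[\coker(s^N-1)]-[\coker(s^N-\vartheta)]:H_N\to H(Y,X').$$

For $\delta\in H(Y,X')$ the classes $\delta\boxtimes\id$ and
$\delta\boxtimes e$ have canonical lifts to $H_N$, with $\vartheta=s$
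and $\vartheta=1$ respectively. The rings $\Z[s^{\pm1}]/(s^N-1)$ and
$\Z[s^{\pm1}]/(s^N-s)$ are free of ranks $N$ and $N-1$. So
$\rho_N(\delta\boxtimes\id)=\delta$ and $\rho_N(\delta\boxtimes e)=0$.
Hence
\begin{equation}\label{retract}
   \rho_N(\delta\boxtimes\pi)=\delta.
\end{equation}
If $\sigma(\delta)=0$, then $\delta\boxtimes\pi$ vanishes in some
$H_N$. By~\eqref{retract}, $\delta=0$. Thus $\sigma$ is injective.

Now let $\alpha\in H(\G,X\wedge\G)$, and lift it to
$\tilde\alpha\in H_N$ for some $N$. Use coordinates $(s,t)$ on the
source $\G_m^2$, and let $(\vartheta,\vartheta')$ be the two
automorphisms in the target. In $H(\G\wedge\G,X\wedge\G\wedge\G)$
consider
   $$\alpha_1=\alpha(s,\vartheta)\boxtimes\pi(t,\vartheta'),\qquad
     \alpha_2=\pi(s,\vartheta)\boxtimes\alpha(t,\vartheta').$$
They differ by the transpositions of the source and of the target. So
$\alpha_1=\alpha_2$ by Lemma~\ref{swap}.

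Take the filtration above for the variables $(s,\vartheta)$, with
$Y=\G_m$ and $X'=X\times\G_m$. The class $\alpha_1$ lifts to
$\tilde\alpha\boxtimes\pi$, and $\alpha_2$ has its canonical lift.
After increasing $N$ these two lifts agree. The operator $\rho_N$ takes
the second to $\alpha$, by~\eqref{retract}. It takes the first to
$\rho_N(\tilde\alpha)\boxtimes\pi$, because the cokernels commute with
the base change $C^{pt}_m\to C^{\G_m}_m$. Therefore
$\alpha=\sigma(\rho_N\tilde\alpha)$.
\end{proof}

\begin{thm}\label{omega}
For every affine $X\in Sm/S$ the bonding map induces an equivalence
   $$x^*h(X)\simeq\Omega_\G\,x^*h(X\wedge\G)$$
in $SH_{S^1}(K)$.
\end{thm}

\begin{proof}
Let $F_0$ and $F_1$ be the $\A^1$-localizations of $h(X)^\natural$ and
$h(X\wedge\G)^\natural$ on smooth affine $K$-schemes. Under~\eqref{H},
the map $F_0\to\Omega_\G F_1$ induces $\sigma$ on $\pi_i$ at $B$. By
Proposition~\ref{cancel} it is an equivalence of presheaves. By
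Lemma~\ref{transfers}, $F_1$ comes from a connective framed presheaf.
So Theorem~\ref{framed}(2) gives
$LF_0\simeq L\Omega_\G F_1\simeq\Omega_\G LF_1$.
\end{proof}

\section{$K$-motives}

\begin{prop}\label{points}
Let $S$ be a base, $K$ a perfect field and $x:\Spec K\to S$ a morphism.
Then $x^*\kappa_S:x^*\kgl_S\to x^*E_S$ is an equivalence.
\end{prop}

\begin{proof}
We may assume that $S$ is affine. The source is effective by
Theorem~\ref{framed}, and the target by Proposition~\ref{effective}. So
it suffices to apply $\Omega^\infty$. Consider
   $$x^*h(S)\to\Omega^\infty x^*\kgl_S\to\Omega^\infty x^*E_S.$$
By Theorem~\ref{framed}(1), $x^*\kgl_S$ is the framed suspension
spectrum of a connective framed presheaf whose underlying object is
$x^*h(S)$. So the first arrow is an equivalence by
Theorem~\ref{framed}(2).

The spectrum $x^*E_S$ is represented by $(x^*h(\G^n))$. Its bonding
maps are equivalences, by Theorem~\ref{omega} applied to $X=\G_m^n$.
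So the composite is an equivalence by~\eqref{loops}.
\end{proof}

\begin{defs}
A point $s\in S$ is \emph{good} if there is a regular local
homomorphism $R\to\cO_{S,s}$, where $R$ is a noetherian local ring with
perfect residue field. The base $S$ is \emph{good} if all its points
are good.
\end{defs}

\begin{exs}
A point with perfect residue field is good: take $R=\cO_{S,s}$. A
regular point whose local ring contains a field is good: take the prime
field for $R$. The following bases are therefore good:
\begin{itemize}
\item[$\diamond$] all fields, and all regular schemes containing a field;
\item[$\diamond$] all $\mathbb Q$-schemes;
\item[$\diamond$] varieties with isolated singularities over a perfect
field;
\item[$\diamond$] schemes smooth over a good base, for instance over
$\Z$ or over the ring of integers of a number field.
\end{itemize}
\end{exs}

Here is the main result of the paper.

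\begin{thm}\label{main}
If $S$ is a good base, then $\kappa_S:\kgl_S\to E_S$ is an equivalence.
There is a symmetric monoidal equivalence
   $$\Mod_{\kgl}(SH(S))\simeq DK(S),$$
which takes $\kgl\wedge X_+$ to $M_K(X)$ for every $X\in Sm/S$. For an
arbitrary base the same holds after inverting the residue
characteristics of the points that are not good.
\end{thm}

\begin{proof}
Let $N_S$ be the cofibre of $\kappa_S$. Suppose that $s$ is good, with
$R$ as in the definition, and let $K$ be the residue field of $R$. The
morphisms from $\Spec\cO_{S,s}$ to $S$ and to $\Spec R$ are regular. By
Lemma~\ref{regular} and Theorem~\ref{framed}(3), $s^*N_S$ is the
pullback of $N_{\Spec R}$ along
   $$\Spec k(s)\to\Spec K\to\Spec R.$$
It vanishes by Proposition~\ref{points}.

If $s$ is not good, then $k(s)$ has characteristic $p>0$. The pullback
of $N_S$ to the perfect closure of $k(s)$ vanishes by
Proposition~\ref{points}. So $s^*N_S[1/p]=0$ by Theorem~\ref{six}(2).

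The statements about $\kappa_S$ now follow from Theorem~\ref{six}(1).
The statements about categories follow from Theorem~\ref{modules}.
\end{proof}

The automorphism $t$ of $\cO_{\G_m}$ defines a class in
$\pi_1h(S)(\G_m)$, and so a morphism $b:T\to\mathbf 1$ in $DK^\eff(S)$.
The \emph{Grayson tower} of $X\in Sm/S$ is
   $$\cdots\xrightarrow{\id\otimes b}M_K(X)\otimes T^{2}
     \xrightarrow{\id\otimes b}M_K(X)\otimes T
     \xrightarrow{\id\otimes b}M_K(X).$$
Over a field this is the tower of~\cite[\S7]{GP}, up to signs. Indeed,
Grayson's map is a morphism of modules which sends a pair
$(P,\vartheta)$ to the class of $\vartheta$ in $K_1$. By the Yoneda
lemma it is determined by its value on the identity correspondence.

\begin{cor}\label{tower}
Let $S$ be good and $X\in Sm/S$. The functor $u$ takes the Grayson
tower of $X$ to the tower $(f_q\KGL\wedge X_+)_{q\geq0}$.
\end{cor}

\begin{proof}
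By Theorem~\ref{main}, $b$ corresponds to a map of $\kgl$-modules
$\Sigma_T\kgl\to\kgl$. It is multiplication by a class whose image in
$KH_1(\G_m)$ is the class of $t$, that is, the Bott element. Bott
periodicity and $\Sigma_Tf_q\simeq f_{q+1}\Sigma_T$ identify the
resulting tower $(\Sigma^q_T\kgl)$ with $(f_q\KGL)$. Now smash with
$X_+$.
\end{proof}

\begin{cor}\label{bivariant}
Let $F$ be a perfect field. Then $DK^\eff(F)$ is equivalent to the
localizing subcategory of $\kgl$-modules generated by the
$\kgl\wedge X_+$. For all $U,X\in Sm/F$ the bivariant groups
of~\cite{GP} are
\begin{align*}
   K_i(U,X)&\cong SH(F)(U_+[i],\kgl\wedge X_+),\\
   H^{p,q}(U,X,\Z)&\cong SH(F)(U_+,\Sigma^{p,q}s_0\KGL\wedge X_+),
   \quad q\geq0.
\end{align*}
\end{cor}

\begin{proof}
Take $x=\id$ in Theorem~\ref{omega}. Then $M\to\Omega_\G(M\otimes\G)$
is an equivalence on the generators of $DK^\eff(F)$, and hence on all
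objects. So $DK^\eff(F)\to DK(F)$ is fully faithful. This is the
cancellation theorem of~\cite{GP1}.

By~\cite[\S8]{GP}, the two bivariant groups are the groups of morphisms
in $DK^\eff(F)$ from $M_K(U)$ to shifts of $M_K(X)$ and of the layers
of its Grayson tower. Apply Theorem~\ref{main} and
Corollary~\ref{tower}.
\end{proof}

We end with the other two kinds of transfers. Part (2) below was proved
after inverting the characteristic in~\cite{B1}. The formula involving
the Hilbert scheme was proved for proper $X$ in~\cite{HJNTY}.

\begin{thm}\label{voev}
$(1)$ For every regular base $S$, and in particular for every field,
there is a symmetric monoidal equivalence
$\Mod_{H\Z}(SH(S))\simeq DM(S,\Z)$. Here $H\Z$ is Voevodsky's motivic
Eilenberg--Mac~Lane spectrum.

$(2)$ Over a perfect field $F$ there is a symmetric monoidal
equivalence $\Mod_{\kgl}(SH(F))\simeq SH^\flf(F)$. For every
$X\in Sm/F$, the infinite loop space of $\kgl\wedge X_+$ is motivically
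equivalent to $\mathrm{Hilb}(\A^\infty_X)^{gp}$.
\end{thm}

\begin{proof}
In case (c), $u(\mathbf 1)=H\Z$ by definition. So (1) is
Theorem~\ref{modules}.

In case (b) over a perfect field, Bachmann shows that
$u(\mathbf 1)\simeq\kgl$ and that cancellation
holds~\cite[Theorems 4.1 and 4.2]{B1}. So Theorem~\ref{modules} gives
the equivalence of categories. It also identifies the infinite loop
space of $\kgl\wedge X_+$ with the motivic localization of
$c_F(-,X)^{gp}$. Finally, $\mathrm{Hilb}(\A^\infty_X)\to c_F(-,X)$ is a
motivic equivalence by~\cite[\S4]{HJNTY}.
\end{proof}

\section{Concluding remarks}\label{remarks}

One would like to have $\Mod_\kgl(SH(S))\simeq DK(S)$ integrally for
every base $S$. We have neither proved nor disproved this.
Theorem~\ref{modules} reduces it to the vanishing of one spectrum, the
cofibre $N_S$ of $\kappa_S$. We have shown that $N_S$ vanishes at every
good point and after pullback to every perfect field. What may remain
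is $p$-power torsion at points that are not good. These have imperfect
residue fields of characteristic $p$. Examples to consider are artinian
rings and ramified discrete valuation rings with such residue fields.

The perfectness of $K$ enters twice. It provides the smooth
stratification in Proposition~\ref{effective}, and it is a hypothesis
of Theorem~\ref{framed}(2). Formula~\eqref{coend} and
Proposition~\ref{cancel} do not depend on it.

Over a general base our results concern the stable category $DK(S)$. We
do not claim that $DK^\eff(S)$ embeds in it.

\appendix
\section{Henselian pairs}

The first lemma is a form of the lifting argument in the localization
theorem of Morel--Voevodsky~\cite{MV}. Henselized simplices are used in
the same way by Levine~\cite{Le} and by
Druzhinin--Kolderup--{\O}stv{\ae}r~\cite{DKO}.

\begin{lem}\label{tube}
Let $C$ be an ind-smooth $A$-algebra and $C\to B$ a surjection. Let
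$C_m$ be the henselization of $C[\Delta^m]$ along the kernel of
$C[\Delta^m]\to B[\Delta^m]$. Then
   $$|F^\natural(C_\bullet)|\to|F^\natural(B[\Delta^\bullet])|$$
is an equivalence for every presheaf of spectra $F$ on smooth affine
$A$-schemes.
\end{lem}

\begin{proof}
Both sides preserve colimits in $F$. So it suffices to show that
$V(C_\bullet)\to V(B[\Delta^\bullet])$ is a trivial Kan fibration for
every smooth affine $A$-scheme $V$.

Let $t_0,\dots,t_m$ be the coordinates on $\Delta^m$ and let $\partial$
be their product. For any ring $C'$ the sequence
   $$0\to C'[\Delta^m]/(\partial)\to\prod_iC'[\Delta^m]/(t_i)\to
     \prod_{i<j}C'[\Delta^m]/(t_i,t_j)$$
is exact. For $C'=C$ it stays exact after the flat base change to
$C_m$. Henselization commutes with quotients. So the $m$th matching
objects of $C_\bullet$ and $B[\Delta^\bullet]$ are $C_m/(\partial)$ and
$B[\Delta^m]/(\partial)$.

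Let $J$ be the kernel of $C_m\to B[\Delta^m]$. The $m$th relative
matching map is then
   $$V(C_m)\to V\bigl(C_m/(J\cap(\partial))\bigr).$$
The pair $(C_m,J\cap(\partial))$ is henselian. Points of a smooth
affine scheme lift along henselian pairs~\cite[Th\'eor\`eme I.8]{Gru},
so this map is surjective.
\end{proof}

Let $(R,J)$ be a henselian pair and put $\bar R=R/J$. Denote by
$R\langle s\rangle$ the henselization of $R[s^{\pm1}]$ along $J$. Let
$M$ be a finitely generated projective $R\langle s\rangle$-module. We
call an endomorphism $\phi$ of $M$ \emph{admissible} if
$\bar R[s^{\pm1}]/(\det\phi)$ is a finite $\bar R$-module. This
property is preserved by direct sums and by maps of henselian pairs.

\begin{lem}\label{coker}
$(1)$ If $\phi$ is admissible, then $\coker\phi$ is a finitely
generated projective $R$-module. Its formation commutes with maps of
henselian pairs.

$(2)$ If $\bar R$ is reduced and $\vartheta$ is an automorphism of $M$,
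then $s^N-\vartheta$ is admissible for all large $N$.
\end{lem}

\begin{proof}
(1) The pair $(M,\phi)$ is defined over an \'etale
$R[s^{\pm1}]$-algebra $D$ with $D/JD=\bar R[s^{\pm1}]$. Put
$d=\det\phi$. The $R$-algebra $D/(d)$ is finitely presented, and it is
finite modulo $J$. Since $(R,J)$ is henselian, Zariski's main theorem
gives
   $$D/(d)=D_1\times D_2,\qquad D_1\text{ finite over }R,\quad D_2=JD_2.$$
Henselizing along $J$ yields $R\langle s\rangle/(d)=D_1$. This
description commutes with maps of henselian pairs. The module
$\coker\phi$ is killed by $d$. So it is finitely presented over $D_1$
and over $R$, and it commutes with base change.

For a prime $\mathfrak p\supset J$ of $R$, admissibility shows that $d$
is nonzero in $k(\mathfrak p)[s^{\pm1}]$. Hence $\phi$ is injective on
the fibre over $\mathfrak p$. By~\cite[11.3.7]{EGA} the cokernel of
$\phi$ over $D$ is $R$-flat at all primes containing $J$. These include
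all maximal ideals of $D_1$. Thus $\coker\phi$ is flat over $R$, and
therefore projective.

(2) Decompose $\Spec\bar R$ into finitely many open and closed pieces.
We may then assume that $M$ has constant rank $r>0$, and that
$\det\vartheta=vs^j$ modulo $J$ with $v\in\bar R^\times$. Here we use
that $\bar R$ is reduced. Modulo $J$ we have
   $$\det(s^N-\vartheta)=s^{Nr}+\sum_{0<i<r}c_is^{N(r-i)}\pm vs^j,$$
where the $c_i\in\bar R[s^{\pm1}]$ do not depend on $N$. For large $N$
the highest and lowest terms are $s^{Nr}$ and $\pm vs^j$. Their
coefficients are units, so the quotient is finite over $\bar R$.
\end{proof}

\end{document}
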